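\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\S{\mathbf{S}}
\def\D{\mathbf{D}}
\def\BB{\mathcal{B}}
\def\NN{\mathcal{N}}
\def\OO{\mathcal{O}}
\def\VV{\mathcal{V}}
\def\SU{{\rm SU}(2,1)}
\def\PU{{\rm PU}(2,1)}
\def\SO{{\rm SO}}
\def\fg{\pi_1}
\def\tr{\operatorname{tr}}

\begin{document}
\title[Spherical CR structures with prescribed holonomy]{Spherical CR structures with prescribed holonomy and their Burns-Epstein invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
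Vu The Khoi showed that the Burns-Epstein invariant of a spherical CR homology sphere is congruent modulo $\Z$ to minus the Chern-Simons invariant of its holonomy. We prove a converse. A representation of the fundamental group of a closed oriented 3-manifold with dense image in $\PU$ is the holonomy of a spherical CR structure if and only if it lifts to the double cover of $\PU$. On a homology sphere, every sufficiently large number allowed by the congruence is the Burns-Epstein invariant of a structure with this holonomy. We apply the result to Seifert fibered homology spheres, in particular to $\Sigma(2,3,11)$.
\end{abstract}
\maketitle

\section{Introduction}

The Burns-Epstein invariant $\mu$ \cite{be} is a real number attached to a closed strictly pseudoconvex CR 3-manifold with trivial holomorphic tangent bundle. For a spherical CR homology sphere with holonomy $\rho$, Khoi \cite{khoi} proved that
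\begin{equation}\label{cong}
\mu\equiv -cs(\rho) \mod \Z,
\end{equation}
where $cs$ is the Chern-Simons invariant, and he evaluated $cs(\rho)$ for Seifert fibered homology spheres. This restricts the values of $\mu$ but leaves two questions open. Which representations are holonomies? Which numbers in the class \eqref{cong} occur?

Exact values of $\mu$ are known for structures with a transverse circle symmetry \cite{be,bhr}, and there are combinatorial and higher-dimensional versions of the invariant \cite{fqw,mat}. Every open orientable 3-manifold has a spherical CR structure \cite{jac}. On closed manifolds, structures have been found family by family, mostly from discrete groups and their deformations \cite{kt,fg,gkl,ag,sch,ac,mx}. We know of no earlier general criterion for a representation to be a holonomy. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a closed connected oriented 3-manifold, and let $\rho:\fg(M)\to\PU$ have dense image.

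\noindent a) The representation $\rho$ is the holonomy of a spherical CR structure inducing the orientation of $M$ if and only if it lifts to the connected double cover of $\PU$.

\noindent b) Let $M$ be a homology sphere. There is a number $\mu_0$ such that a real number $x\ge\mu_0$ is the Burns-Epstein invariant of such a structure with holonomy $\rho$ if and only if $x\equiv-cs(\rho)\mod\Z$.
\end{theorem}

Thus \eqref{cong} cannot be refined to an equality, or to a congruence with a larger modulus, for any dense representation. Part a) is a 3-dimensional analogue, for dense representations, of the theorem of Gallo, Kapovich and Marden on complex projective surfaces \cite{gkm}. It implies that every closed hyperbolic 3-manifold has a finite cover with a spherical CR structure. We do not decide whether the restriction $x\ge\mu_0$ is needed.

It is easy to find a structure that is branched along a curve. We remove the branching one short segment at a time, using Eliashberg's theorem on folds \cite{el}. Each step uses up an immersed ball, taken from a finite list, which must already be present in the manifold. We do not control the number of steps. So we first install a surface along which the structure can be grafted any number of times, each grafting supplying new copies of these balls.

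Several ingredients adapt known ideas. Grafting and bubbling come from projective surfaces \cite{go,gkm}, and branched CR structures appear in \cite{fjw}. Lemma \ref{ball} is a variant of Po\'enaru's pleating argument, and Lemma \ref{band} uses a variant of the Montesinos move \cite{mon}. Proposition \ref{neck} is a CR version of the necklaces of \cite{glt,kap}, combined with the gluing of real and complex Fuchsian pieces from \cite{gkl}. Reduction to finitely many standard holes is also the strategy of \cite{bem} for contact structures.

Section 2 collects the immersion theory that we need, and Section 3 compares two structures with the same holonomy. Section 4 treats branched structures. In Section 5 we construct the grafting surface. Theorem \ref{main} is proved in Section 6 and applied in Section 7.

\section{Preliminaries}

Put $X=\S^3$ and $G=\PU$. All 3-manifolds are oriented, and their immersions in $X$ preserve orientation. By a \textit{structure} we mean a spherical CR structure, given by a holonomy representation and an equivariant immersion of the universal cover in $X$. Equivalently, it is a flat $X$-bundle with a section transverse to the horizontal foliation, called the \textit{developing section}. On a compact manifold, transversality persists under $C^0$-small changes of the flat connection.

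We often glue two pieces along a surface on which their developing maps agree. The glued map is a local homeomorphism, and we use it to pull back the smooth structure of $X$. In dimension 3 this does not affect the diffeomorphism type. Corners are rounded without comment.

Let $\hat G$ be the connected double cover of $G$. The group $G$ retracts to ${\rm U}(2)$, the frame bundle of $X$ retracts to $\SO(4)$, and $\fg {\rm U}(2)\to\fg\SO(4)$ is onto. Hence $\hat G$ is the group of lifts of elements of $G$ to the spin structure of $X$. A structure on a spin manifold therefore has a \textit{lifted holonomy} with values in $\hat G$. Changing the spin structure by a class in $H^1(\,\cdot\,;\Z/2)$ multiplies the lift by that class. Since oriented 3-manifolds are spin, the condition in Theorem \ref{main} a) is necessary.

Let $f$ be an immersion in $X$ defined near a closed subset $A$ of a 3-manifold $Z$. We say that $f$ \textit{extends formally} if $df$ extends to a fiberwise isomorphism $TZ\to TX$. Since $X$ is 2-connected and $\pi_2\SO(3)=0$, the only obstruction lies in $H^2(Z,A;\fg\SO(3))$. We use two theorems of Smale and Hirsch \cite{sm,hi}. First, any two immersions $\S^2\to X$ are regularly homotopic. Second, an immersion given near the attaching region of a handle of index at most 2 extends to a neighborhood of the core if it extends formally.

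\begin{lemma}\label{ext}
Let $Y$ be a compact spin 3-manifold, and let $\hat\rho:\fg(Y)\to\hat G$ be a lift of a representation $\rho$. Let $A\supset\partial Y$ be a compact connected submanifold of codimension $0$, with a structure whose lifted holonomy is the restriction of $\hat\rho$. Then the structure extends, with holonomy $\rho$, to the complement of finitely many disjoint balls in $Y\setminus A$.
\end{lemma}
\begin{proof}
The developing section extends to a section $s$ over $Y$, because $X$ is 2-connected. Its derivative over $A$ is a spin isomorphism from $TY$ to the vertical tangent bundle along $s$. This isomorphism extends over $Y$, because ${\rm Spin}(3)$ is 2-connected. Now apply the Smale-Hirsch theorem to the handles of index at most 2 of $(Y,A)$, keeping the homotopy class of the isomorphism on the 1-handles.
\end{proof}

A map has a \textit{fold} along a surface $\Sigma=\{t=0\}$ if it is locally of the form $(x,y,t)\mapsto(x,y,t^2)$. We need the following case of Eliashberg's relative folding theorem \cite[Theorem 2.2]{el}; see also \cite{em,ry}.

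\begin{theorem}[Eliashberg]\label{fold}
Let $\Sigma$ be a closed two-sided surface in a 3-manifold $Y$ without boundary. Let $C\subset Y$ be a closed set whose complement is connected, is relatively compact, and meets $\Sigma$. Let $\Phi:TY\to TX$ be a bundle map that is a fiberwise isomorphism off $\Sigma$. Suppose that near $\Sigma\cup C$ it is the differential of a map $f$ with a fold along $\Sigma$. Then there is a map $Y\to X$ whose only singularity is a fold along $\Sigma$, which equals $f$ near $C$ and is homotopic to the map underlying $\Phi$.
\end{theorem}

We call a compact 3-manifold, with an immersion in $X$ given near its boundary, \textit{fillable} if the boundary values extend to an immersion of the whole manifold.

\begin{lemma}\label{absorb}
a) Let $Z$ be compact and connected, and let $f$ be an immersion near $\partial Z$ that extends formally. Given a disc $\Delta\subset\partial Z$, one can attach an immersed ball $W$ to $Z$ from the outside, along a subdisc of $\Delta$, so that $Z\cup W$ is fillable.

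\noindent b) There are two immersions of a ball in $X$, with the same boundary values, which together form a map $\S^3\to X$ of degree $1$.
\end{lemma}
\begin{proof}
a) Extend $f$ to an outer collar of $\partial Z$. Let $W$ be a small half-ball in this collar resting on $\Delta$, and put $Z_1=Z\cup W$. Choose a collar of $\Sigma=\partial Z_1$ in $Z_1$ that contains $W$ and on which $f$ is defined. Let $Y$ be $Z_1$ with a mirror copy of this collar attached along $\Sigma$. Folding $Y$ onto $Z_1$ and composing with the formal extension gives a bundle map $\Phi$ as in Theorem \ref{fold}.

Let $W'\subset W\setminus Z$ be a smaller half-ball resting on $\Sigma$. Let $Y\setminus C$ be the interior of the union of $Z_1$ and the mirror copy of $W'$. Restrict the map given by Theorem \ref{fold} to $Z_1$ and to the mirror copy of $W$. After replacing the normal coordinate $t$ by $t^2$, we obtain immersions of $Z_1$ and of $W$. They agree on $W\cap\Sigma$. The first equals $f$ on $\partial Z\setminus W$, and the second equals $f$ near $W\cap Z$. So the second is the required immersed ball and the first is the filling.

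b) Start with the standard map $\S^3\to X$ folded along the equator. Using a parallelization of $X$, change the map underlying its differential inside a small ball so that it has degree 1. Then apply Theorem \ref{fold} with $C=\emptyset$.
\end{proof}

\section{Relation to the developing section}

Two sections $s_0,s_1$ of an oriented $X$-bundle over a closed 3-manifold have a primary difference $d(s_0,s_1)\in\Z$. It is additive, and in a trivial bundle it equals $\deg s_1-\deg s_0$. It is also the number of points where $s_0=s_1$, counted with the sign of $\det(ds_1-ds_0)$.

\begin{prop}\label{deg}
Let $J_0,J_1$ be structures on a homology sphere $M$ with the same holonomy $\rho$ and with developing sections $s_0,s_1$. Then
$$\mu(J_1)-\mu(J_0)=-d(s_0,s_1).$$
\end{prop}
\begin{proof}
Lift $\rho$ to $\SU$ and trivialize the flat principal bundle $E$. As in the proof of \cite[Proposition 3.1]{khoi}, $\mu(J_i)$ is the integral of the transgression form $\Theta$ of the flat connection over a section $M\to\SU$ covering $s_i$. The form $\Theta$ is closed and depends only on $\rho$. We have $H_3(E)=H_3(M)\oplus H_3(\SU)$. The second summand is generated by ${\rm SU}(2)$, which maps diffeomorphically onto $X$. Hence the difference is $d(s_0,s_1)\int_{{\rm SU}(2)}\Theta$. The last integral is $\mu(\S^3)=-1$ \cite{be}.
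\end{proof}

Let $S$ be a closed surface, and suppose that a structure on $N=S\times\S^1$ has trivial holonomy along $\S^1$. Its flat bundle is pulled back from $S$, where there is a unique homotopy class of sections $s_0$. We put $d(N)=d(s_0,s)$, where $s$ is the developing section.

\section{Branched structures and tubes}

\begin{define}
A \textit{branched structure} is defined like a structure, except that along a 1-dimensional submanifold $R$, the \textit{branch locus}, the developing map has the local form $(z,t)\mapsto(z^3,t)$, where $(z,t)\in\C\times\R$.
\end{define}

For an embedded disc $\Delta\subset X$, take the double cover of $X$ branched along $\partial\Delta$ and cut it open along one lift of $\Delta$. The result is a ball $\BB(\Delta)$, mapped to $X$. Its two faces are copies of $\Delta$ and meet at the angle $4\pi$.

\begin{lemma}\label{ball}
Every immersion $\partial B^3\to X$ extends to the developing map of a branched structure on $B^3$, whose branch locus is a nonempty link in the interior.
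\end{lemma}
\begin{proof}
For immersions $u,v:\S^2\to X$, write $u\to v$ if they are the two ends of a branched structure on $\S^2\times[0,1]$ with a nonempty branch link in the interior. This relation is transitive. We first show that $u\to u$.

Extend $u$ to an immersion $F$ of $\S^2\times[-1,1]$. After rescaling the interval, there are discs $D_1,\dots,D_m$, whose interiors cover $\S^2$, such that $F$ embeds each $D_i\times[-1,1]$. Let $\phi_i$ be a partition of unity subordinate to these interiors, and put
$$a_i=\frac{i}{m+1}-\sum_{j<i}\phi_j,\qquad b_i=a_i-\phi_i,\qquad b_0=0 .$$
Then $b_{i-1}<a_i$ and $a_{m+1}=0$. Take the $m+1$ slabs $\{b_{i-1}\le t\le a_i\}$, each immersed by $F$. Outside $D_i$ we have $a_i=b_i$, and there we glue the top of the $i$-th slab to the bottom of the next.

Let $\Delta_i$ be the image of the graph of $a_i$ over $D_i$. Attach $\BB(\Delta_i)$ to the top of the $i$-th slab along one face, and remove from it the copy of $F(\{b_i\le t\le a_i\})$ adjacent to the other face. The new face matches the bottom of the next slab over $D_i$, and we glue them. The total angle around $\partial\Delta_i$ is $\pi+4\pi+\pi$. Hence $u\to u$.

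Perturbing either end gives $u\to v$ and $v\to u$ for all $v$ near $u$. By Smale's theorem, $u\to v$ for all $u$ and $v$. Now take for $u$ the boundary of an embedded ball.
\end{proof}

\begin{lemma}\label{band}
Let $\beta$ be a band attached to the branch locus $R$ of a branched structure, with no condition on orientations. The structure can be changed in a small ball around $\beta$ so that the new branch locus is the result of band surgery on $R$ along $\beta$. The holonomy is unchanged.
\end{lemma}
\begin{proof}
By general position, and after narrowing $\beta$, the developing map $f$ is injective on $\beta$. We may assume that near each end the band is $\{0\le z\le\epsilon,\ |t|\le 2a\}$, in coordinates in which $f(z,t)=(z^3,t)$. We may also assume that the rest of $f(\beta)$ misses the cylinder $P=\{|w|\le\epsilon^3,\ |t|\le a\}$.

Let $\Delta$ be $\beta$ with the parts $z<\epsilon/2$ removed at both ends. Cut along $\Delta$ and insert $\BB(f(\Delta))$. The manifold is unchanged, and the branch locus becomes $R\cup\partial\Delta$.

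Over $P$ we now have the product of an interval with a connected 5-sheeted cover of a disc. Its monodromy consists of two 3-cycles with one common letter. So it is equivalent to the polynomial $p(z)=\int_0^z(w^2-1)^2dw$ over a large disc. The polynomials
$$p_\theta(z)=\int_0^z(w^2-e^{2i\theta})^2dw$$
have local degree 3 at $\pm e^{i\theta}$ and no other critical points, and $p_{\pm\pi}=p$. Replace $(p(z),t)$ by $(p_{\theta(t)}(z),t)$, where $\theta$ runs from $0$ to $\pm\pi$. Since $p_\theta-p$ has degree at most 3, this change can be cut off for large $|z|$ without creating critical points.

The change inserts a half twist, of either sign, between $R$ and the short side of $\partial\Delta$. This is surgery along a half-twisted band across the gap between them. Doing it at both ends, with cancelling twists, gives surgery along $\beta$.
\end{proof}

A component of $R$ has a neighborhood $U$ on which $\Z/3$ acts by the local deck transformations. The quotient $\bar U$ has an unbranched structure and contains the image $K$ of the component. We may compose $U\to\bar U$ with a compactly supported isotopy of $\bar U$, without changing the holonomy. Thus $K$ can be put in general position and then, by Legendrian approximation, made Legendrian. Parts that are already Legendrian can be kept fixed.

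We shall describe tubes around $K$ in the Heisenberg group $\NN=X\setminus\{\infty\}=\C\times\R$. Let $\xi,\zeta,\eta$ be the elements of the Lie algebra of $G$ that generate the left translations by $(s,0)$, the rotations of $\C$, and the dilations $\delta_r(w,t)=(rw,r^2t)$. Put $\tau=e^\xi$ and $\Pi=\{{\rm Re}\,w=0\}$. Identify $\Pi$ linearly with $\C$ so that the diffeomorphism $(s,p)\mapsto e^{s\xi}p$ from $\R\times\Pi$ to $\NN$ preserves orientation and the unit disc $\D$ is $\{|w|^2+t^2\le1\}$. For a path $h$ in $G$ put
$$T_h(s,p)=h(s)p,\qquad p\in\Pi .$$

Let $K(u)$ be a Legendrian curve in $\NN$, parametrized by the arclength of its projection to $\C$, and let $\kappa$ be the curvature of that projection. Let $\phi(u)\in G$ be the rotation followed by a left translation that takes $0$ to $K(u)$ and the direction $(1,0)$ to $K'(u)$. Then $\phi^{-1}\phi'=\xi+\kappa\zeta$. Given a positive function $r(u)$, define $s$ by $du/ds=r$ and put $h(s)=\phi(u)\delta_{r(u)}$. Since ${\rm Ad}(\delta_r^{-1})\xi=\xi/r$, we get
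\begin{equation}\label{frame}
h^{-1}\dot h=\xi+r\kappa\,\zeta+r'(u)\,\eta .
\end{equation}
The planes $\phi(u)\Pi$ are transverse to $K$. So for $p$ in a fixed disc and $r$ small, $T_h$ parametrizes a thin tubular neighborhood of $K$.

\section{Structures on products of a surface and a circle}

Let $P$ be a totally real plane or a complex line in $H^2_\C$. The endpoints of normal geodesics identify $X\setminus\partial P$ with the unit normal bundle of $P$. Suppose that a hyperbolic surface $F$ is developed in $P$, with holonomy in $\SO_0(2,1)$ or in ${\rm SU}(1,1)$ respectively. Then its unit normal bundle has a structure, with trivial holonomy along the fibers. We call $F$ \textit{real} or \textit{complex} accordingly.

For the orientation induced by $X$, the Euler number of this circle bundle is the self-intersection number of $F$ in the complex surface. It equals
\begin{equation}\label{euler}
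-\chi(F)\ \text{ if $F$ is real},\qquad \chi(F)/2\ \text{ if $F$ is complex}.
\end{equation}
Indeed, in the real case the normal bundle is $J(TF)$, and a frame $(e_1,e_2,Je_1,Je_2)$ is negatively oriented. In the complex case the normal bundle is a square root of $TF$. It is essential below that the two signs are opposite.

\begin{prop}\label{neck}
Let $K\subset\NN$ be a Legendrian knot with an arbitrary framing. There exist an arbitrarily thin tubular neighborhood $T$ of $K$, a compact oriented surface $Q$ with connected boundary, and a structure on $Q\times\S^1$ with the following property. The developing map identifies a collar of the boundary with a collar of $\partial T$ in $T$, taking $\S^1$ to the meridian and $\partial Q$ to the framing.
\end{prop}
\begin{proof}
\textit{Step 1. Following the knot.} Take a real surface of genus one with one cusp and one geodesic boundary. Cut off the cusp along a horocycle, and call the result $F_1$. Normalize so that $\partial P$ is the closure of the axis $\{e^{s\xi}0\}$ and the cusp has holonomy $\tau$. The normal circles over the horocycle sweep out a cylinder $\{e^{s\xi}p: p\in\partial\Delta\}$, where $\Delta\subset\Pi$ is a disc around $0$. The bundle over $F_1$ lies on the inner side of this cylinder. Isotope the fibration near the boundary so that the fibers there lie in the planes $e^{s\xi}\Pi$.

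Join the two boundary circles of $F_1$ by an arc, and let $F_n$ be the $n$-fold cyclic cover dual to it. Over a collar of the horocycle $\R/n\Z$, the flat bundle has a trivialization in which the connection is $\xi\,ds$ and the developing section is $(s,p)\mapsto p$. Apply \eqref{frame} to $K$ with $r={\rm length}(K)/n$. This gives $h:\R/n\Z\to G$ with $h^{-1}\dot h=\xi+O(1/n)$. On the collar, replace the connection by $h^{-1}\dot h\,ds$.

We claim that this extends to a flat connection on $F_n$ that is uniformly $O(1/n)$-close to the old one and is unchanged near the geodesic boundary. Take a thin rectangle around each of the $n$ lifted arcs. Where it meets the collar, the two connections differ by a gauge transformation that is $O(1/n)$-close to the identity in $C^1$. Cut this gauge transformation off along the rectangle.

It remains to extend over $n$ isometric one-holed tori. The holonomy around each is $O(1/n)$-close to its old value $[a,b]$. The elements $a,b$ generate a Zariski dense subgroup of $\SO_0(2,1)$, so they fix no nonzero vector in the Lie algebra of $G$. Therefore the commutator map $G\times G\to G$ is a submersion at $(a,b)$. The new boundary holonomy is thus $[a',b']$, with $a',b'$ within $O(1/n)$ of $a,b$. Take a flat connection with holonomy $(a',b')$ that is $O(1/n)$-close to the old one, and match it at the boundary by a $C^1$-small gauge transformation. This proves the claim.

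For large $n$ the old section is still transverse. We obtain a structure on the circle bundle over $F_n$, one of whose boundary tori develops onto the boundary of $T=T_h(\R/n\Z\times\Delta)$. Fix such an $n$.

\textit{Step 2. Adjusting the framing.} Close the geodesic boundary of $F_n$ with a real surface $F'$ of genus $g'\ge2$. Take also a closed complex surface $F''$ of genus $g''\ge2$. Choose them so that each has a nonseparating simple closed geodesic with holonomy $\delta_\lambda$, where $\lambda$ is close to 1 and independent of $g',g''$. This is possible for $F''$ because the sign of a lift to ${\rm SU}(1,1)$ can be prescribed on a nonseparating curve. By the collar lemma these geodesics have wide collars.

Consider $(\NN\setminus\{0\})/\delta_\lambda=\S^2\times\S^1$, where the circles are the orbits of the dilations. Let $p_\pm\in\S^2$ correspond to the two halves of the axis $\{e^{s\xi}0\}$, and let $q_\pm$ correspond to the halves of the vertical axis. The circle bundle over the collar in $F'$ is the complement of two solid tori around $p_\pm\times\S^1$. The bundle over the collar in $F''$ is the complement of two solid tori around $q_\pm\times\S^1$. Each solid torus is the product of a disc with $\S^1$, and the discs shrink to points as the collars widen. So we may assume that the four discs are disjoint.

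Delete the bundles over both collars. For each sign, insert the complement in $\S^2\times\S^1$ of the two solid tori around $p_\pm\times\S^1$ and $q_\pm\times\S^1$. This is the product of an annulus with $\S^1$, and the circle fibration extends over it by concentric circles in the annulus. The fibers turn in opposite directions around $p_+$ and $p_-$, and likewise around $q_+$ and $q_-$. Hence the fibers can be oriented consistently.

We now have an oriented circle bundle over an oriented surface $Q$ with one boundary circle, so it is $Q\times\S^1$. The curve $\partial Q$ is a longitude of $T$. By \eqref{euler}, its framing number is a constant plus or minus $2g'-g''$. Every framing is therefore obtained, and with $g',g''$ as large as we wish.
\end{proof}

\begin{theorem}\label{prod}
Let $\Gamma\subset G$ be a dense subgroup. Let $H_0$ be a handlebody carrying a structure with holonomy in $\Gamma$, and let $e_1,\dots,e_k$ be a basis of $\fg(H_0)$. There exist a handlebody $H$ with boundary $S$ and a structure on $N=S\times\S^1$ such that:

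\noindent (i) The holonomy factors through $\fg(N)\to\fg(S)\to\fg(H)$ and takes values in $\Gamma$. For some spin structure on $H$, the lifted holonomy of a collar of $S$ also factors through $\fg(H)$.

\noindent (ii) $N$ contains two copies of $H_0$ with its structure. Every $e_j$ has degree $1$ over $\S^1$ in the first copy, and degree $-1$ in the second.

\noindent (iii) $d(N)<0$.
\end{theorem}
\begin{proof}
\textit{Step 1. A branched structure.} Let $Q_0$ be an oriented surface of genus $k$ with one boundary circle and standard generators $a_j,b_j$. Attach a pair of pants to it, to get a surface $Q_1$ with two boundary circles. Let $A$ be an annulus with a free orientation-reversing involution $\iota$. Extend $\iota$ to $A\times\S^1$ by $\iota(x,z)=(\iota x,\bar z)$; this extension preserves orientation.

Glue $(A\times\S^1)/\iota$ to one boundary torus of $Q_1\times\S^1$, respecting the two factors. To the other boundary torus glue a solid torus $U$ whose meridian is the fiber $t=\S^1$. Let $R$ be the core of $U$, and let $Y$ be the resulting closed manifold. Then $\fg(Y)$ is free on the $a_j$, the $b_j$, and the core $c$ of the M\"obius band $A/\iota$.

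Embed $H_0$ in $Q_0\times\S^1$ so that $e_j$ represents $a_jt$. Define a representation of $\fg(Y)$ by sending $a_j$ to the holonomy of $e_j$, and sending $b_j$ and $c$ to $1$. It is trivial on $R$. Fix a spin structure on $Y$. The lifted holonomy of $H_0$ extends to $\fg(Y)$, since the $a_j$ are part of a basis. By Lemmas \ref{ext} and \ref{ball}, the structure on $H_0$ extends to a branched structure on $Y$. Its branch locus $R_0$ is nonempty and lies in balls disjoint from $H_0$.

Consider the homomorphism $\fg(Y\setminus U)\to\Z/2$ that sends $t,a_j$ to $1$ and $b_j,c$ to $0$. It vanishes on $H_0$ and is nonzero on the meridian of $U$. A dual surface shows that $R$ is null-homologous modulo 2 in $Y\setminus H_0$. So, after a small isotopy, $R_0\cup R$ bounds a connected embedded surface in $Y\setminus H_0$, possibly nonorientable. This surface is built from $R_0$ by attaching bands only. By Lemma \ref{band} we may therefore assume that the branch locus is $R$.

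\textit{Step 2. Removing the branch locus.} As in Section 4, we may assume that $R$ develops onto a Legendrian knot $K\subset\NN$. A neighborhood of $R$ is then a triple branched cover of a neighborhood of $K$. The boundary circle of $Q_1$ on $\partial U$ is a longitude of $R$, and it projects to a framing of $K$. Apply Proposition \ref{neck} to this framing, and call the surface $Q_2$. We may take $U$ to be the preimage of $T$. Replace $U$ by the triple cover of $Q_2\times\S^1$ in the direction of $\S^1$.

With $Q=Q_1\cup Q_2$, this gives an unbranched structure on $(Q\times\S^1)\cup(A\times\S^1)/\iota$. This manifold has the double cover
$$N=S\times\S^1,\qquad S=Q\cup A\cup\iota Q .$$
The deck transformation $\iota$ reverses $\S^1$, so (ii) holds.

Put $H=Q\times[0,1]$. Identify $\partial H$ with $S$ so that $(x,0)$ and $(x,1)$ correspond to $x$ and $\iota x$. The holonomy is trivial on $t$ and on $c$, so it factors through $\fg(H)=\fg(Q)$.

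Pull back a spin structure from $N/\iota$. The lifted holonomy of $c$ is central, so the lifted holonomy of $S$ also factors through $\fg(H)$. The quadratic form $q$ of this spin structure on $H_1(S;\Z/2)$ (see \cite{jo}) is $\iota$-invariant. The meridians of $H$ have classes $x+\iota x$ with $x\in H_1(Q;\Z/2)$, and
$$q(x+\iota x)=2q(x)+x\cdot\iota x=0 .$$
So the spin structure extends over $H$.

\textit{Step 3. The degree.} Let $F$ be $F'$ or $F''$ with its collar deleted. Over $F$, identify the flat $X$-bundle with the unit sphere bundle of $TH^2_\C|_F$. The developing section is then the unit normal vector. Choose a vector field $v$ on $F$ that has nondegenerate zeros and restricts to a unit tangent field of $\partial F$. Choose a normal field $w$ that is supported near the zeros of $v$ and does not vanish at them. Let $s_0$ be the direction of $v+w$. Extend $s_0$ over the rest of $S$, independently of $g'$ and $g''$.

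Over $F$ the two sections meet at three points above each zero of $v$. At such a point, the unit normal bundle and the unit sphere have the same oriented tangent space. The sign of the point is therefore that of $\det(-dv)$, which is the index of the zero. Since $S$ contains two copies of $Q$,
$$d(N)=6\chi(F')+6\chi(F'')+\text{constant}.$$
This is negative for large $g',g''$.

\textit{Step 4. Moving the holonomy into $\Gamma$.} The group $\fg(Q)=\fg(Q_0)*\fg(Q_2)$ is free, and the first factor already maps into $\Gamma$. Since $\Gamma$ is dense, an arbitrarily small change of the flat connection on $Q$, supported away from $Q_0$, takes the whole holonomy into $\Gamma$. Pull this change back by $N\to S\subset H\to Q$. The developing section stays transverse, and the two copies of $H_0$ are unchanged. The statement on lifted holonomy and the value of $d(N)$ persist by continuity.
\end{proof}

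\section{Realization of dense representations}

Let $\Gamma=\rho(\fg(M))$ be dense. We begin by describing the holes that we shall fill.

Let $b(s,z)=e^{s\xi}(z^3)$ on $\R\times\C$. Along the circle $\{0\}\times\partial\D$ the differential of $b$ makes two full turns, so it is trivial in $\fg\SO(3)$. This is the reason for branching to order 3. By the Smale-Hirsch theorem there is an immersion $c$ of a neighborhood of $\{0\}\times\D$ that equals $b$ near $\{0\}\times\partial\D$.

Fix a smooth function $\varphi$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. For $g$ near $\tau$, the path $\gamma_g(s)=\exp(\varphi(s)\log(g\tau^{-1}))e^{s\xi}$ joins $1$ to $g$. For $\omega^3=1$, the \textit{block} $B(g;\omega)$ is the cylinder $[0,1]\times\D$ with the following immersion near its boundary:
$$c(s,z)\ \text{ near } s=0,\qquad \gamma_g(s)(z^3)\ \text{ near } |z|=1,\qquad g\,c(s-1,\omega z)\ \text{ near } s=1 .$$
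If $Z$ is any such piece, $gZ$ denotes the same piece with its immersion composed with $g$. Stacking blocks gives a ball, with an immersion near its boundary,
$$B(l_1,\dots,l_n;\omega)=B(l_1;1)\cup l_1B(l_2;1)\cup\dots\cup l_1\cdots l_{n-1}B(l_n;\omega).$$

\begin{lemma}\label{shadow}
For every small neighborhood $\OO$ of $\tau$ there exist $\epsilon>0$ and $g_1,\dots,g_k\in\Gamma\cap\OO$ with the following property. Let $n$ be a positive integer. Let $h:[0,n]\to G$ satisfy $h(0)=1$ and $|h^{-1}\dot h-\xi|<\epsilon$, with $h^{-1}\dot h=\xi$ near the ends. Then there exist
$$l_1,\dots,l_{n-1}\in\{g_1,\dots,g_k\},\qquad l_n\in\OO,\qquad l_1\cdots l_n=h(n),$$
and an embedding $\psi:[0,n]\times\D\to[0,n]\times2\D$ onto a tubular neighborhood of the axis, equal to the inclusion near the ends, such that
\begin{equation}\label{psi}
T_h\,\psi(i-1+s,p)=l_1\cdots l_{i-1}\gamma_{l_i}(s)p\qquad(0\le s\le1,\ 1\le i\le n).
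\end{equation}
\end{lemma}
\begin{proof}
Let $\VV$ be a small relatively compact neighborhood of $1$ with $\VV^{-1}\tau\VV^2\subset\OO$. Take $\epsilon$ so small that $h(i-1)^{-1}h(i)\in\tau\VV$ for all $i$. By density and compactness, some finite set $\{g_1,\dots,g_k\}\subset\Gamma\cap\VV^{-1}\tau\VV^2$ meets $x\VV$ for every $x\in\VV^{-1}\tau\VV$. So we can choose $l_1,\dots,l_{n-1}$ successively in this set, with $l_1\cdots l_i\in h(i)\VV$. The equation $l_1\cdots l_n=h(n)$ then gives $l_n\in\VV^{-1}\tau\VV$.

Translate both $T_h$ and the right side of \eqref{psi} by $h(i)^{-1}$. Over $[i-1,i+1]$, both maps are then $C^1$-close to the diffeomorphism $(s,p)\mapsto e^{(s-i)\xi}p$. The error tends to zero with $\VV$ and $\epsilon$, uniformly in $i$, $n$ and $h$. The two maps agree near $s=0$ and $s=n$. So the local inverses of $T_h$ define a map $\psi$ that satisfies \eqref{psi} and is uniformly $C^1$-close to the inclusion. Its domain is convex, so it is an embedding, and its image is a tubular neighborhood of the axis.
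\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a lift $\hat\rho$ of $\rho$ and a spin structure on $M$. For a small $a>0$, consider two separate balls, both immersed by $c$:
$$I=[-a,0]\times a\D,\qquad V=[-a,0]\times 2a\D .$$
Each has a copy of the disc $D=\{-a\}\times a\D$ in its boundary. The ball $I$ attaches to the face $s=0$ of any block.

\textit{Step 1. The last block.} Apply Lemma \ref{absorb} a) to the three balls $B(\tau;\omega)\cup I$. We get immersed balls $W_\omega$, attached along disjoint subdiscs of $D$, such that $B(\tau;\omega)\cup I\cup W_\omega$ is fillable. Being an immersion is an open condition. So there is a neighborhood $\OO$ of $\tau$ such that
\begin{equation}\label{last}
B(g;\omega)\cup I\cup W_\omega\ \text{ is fillable for all $g\in\OO$ and all $\omega$}.
\end{equation}
Let $\epsilon$ and $g_1,\dots,g_k$ be given by Lemma \ref{shadow} for this $\OO$.

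\textit{Step 2. The other blocks.} For each $j$ choose an immersed 1-handle $E_j$ that runs from a subdisc of $D$ to a disc in $g_j(\partial V\setminus D)$. Choose all attaching discs, including those of the $W_\omega$, to be disjoint in $\partial V$. The union
$$B(g_j;1)\cup I\cup E_j\cup g_jV$$
is a ball with an immersion near its boundary. Its boundary contains copies of both ends of $g_jI$. One is the disc $\{1\}\times a\D$ in the block, and the other is $g_jD\subset g_j\partial V$. Drill an unknotted tunnel between these discs, and immerse the tunnel as $g_jI$. The complement of the tunnel is a solid torus $Z_j$, with an immersion near its boundary.

The obstruction to extending this immersion formally is an element of $\fg\SO(3)$, read along the meridian of $Z_j$. The meridian runs once over $E_j$. So we can remove the obstruction by giving the immersion of $E_j$ a full twist, if necessary. Lemma \ref{absorb} a) now gives an immersed ball $W_j$, attached to the side of $E_j$, such that
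\begin{equation}\label{step}
Z_j\cup W_j\ \text{ is fillable}.
\end{equation}

Attach both ends of every $E_j$ to a single copy of $V$, the second end by means of $g_j$. Add all the $W_j$ and $W_\omega$. Finally take the two immersed balls of Lemma \ref{absorb} b), let $W_*$ be the one of larger degree, and join it to the side of $E_1$ by a thin immersed tube. The result is a handlebody $H_0$ with a structure. The loop $e_j$ through $E_j$ has holonomy $g_j\in\Gamma$. Let $H$ and $N=S\times\S^1$ be given by Theorem \ref{prod}.

\textit{Step 3. The grafting region.} In the cover $S\times\R$ of $N$, the first copy of $V$ has lifts $V_i$, $i\in\Z$, and every $E_j$ leads from $V_i$ to $V_{i+1}$. So each word $j_1,\dots,j_{n-1}$ and each $\omega$ determine an embedded \textit{chain} of balls
\begin{equation}\label{chain}
(E_{j_1}\cup W_{j_1})\cup V_1\cup\dots\cup(E_{j_{n-1}}\cup W_{j_{n-1}})\cup V_{n-1}\cup W_\omega ,
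\end{equation}
which starts on the disc $D\subset\partial V_0$. The union of all these chains is a thickened graph whose height is bounded below.

Let $N^-$ be the union of a region $S\times(-\infty,t_0]$ lying below $V_0$ and all the chains, the ball $V_0$, and a thin tube joining them. Choose the tube to avoid $D$ and the chains. The second copy of $H_0$ gives descending chains and, in the same way, an upper region $N^+$. For large integers $m$, say $m\ge m_0$, let $N_m$ be the region between $N^-$ and the translate of $N^+$ by $m$.

Each $N_m$ is diffeomorphic to $S\times[0,1]$. The holonomy and the structure near the boundary do not depend on $m$. Each boundary component contains a copy of $D$. Any prescribed ascending chain and descending chain, starting on these two discs, lie in $N_m$ and are separated by a level surface once $m$ is large enough.

\textit{Step 4. A structure on $M$ with two holes.} The group $\fg(H)$ is free, so the holonomy $\fg(H)\to\Gamma$ lifts to $\fg(M)$. Realize this lift by an embedding $H\subset M$, and identify a collar of $\partial H$ with $N_{m_0}$, preserving orientations. Twisting the 1-handles of the embedding realizes every spin structure on $H$. By Theorem \ref{prod} (i), we may therefore assume that the lifted holonomy of $N_{m_0}$ is the restriction of $\hat\rho$.

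We carry out the following construction in each of the two components of $M\setminus N_{m_0}$. Attach a copy of $I$ to the disc $D$. Attach to $I$ a cylinder $[0,2L+1]\times2\D$, where $L$ is an integer, large in terms of $\epsilon$. Put $C=[0,2L+1]\times\D$. Use $b$ as the developing map on the part $|z|\ge1$ of the cylinder. On thin outer collars of the two end discs of $C$, use $c$ and its translate by $\tau^{2L+1}$.

The added piece is simply connected. So Lemmas \ref{ext} and \ref{ball} extend the structure to a branched structure, with holonomy $\rho$, on the complement of the two copies of $C$.

Now put the map $b$ on the interior of $C$ as well. The developing map is then discontinuous across the two end discs of $C$, but these discs will remain in the boundary of the hole. By Lemma \ref{band}, join every closed component of the branch locus to the middle segment $(L,L+1)\times\{0\}$ of the axis. The bands can be chosen to avoid $I$, the collars, and the parts $s\le L$ and $s\ge L+1$ of the cylinder.

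The branch locus is now a single arc $R$. The closed components lay in balls, so $R$ is homotopic to the axis relative to its ends. Hence its two straight ends develop as before. Let $U$ be the union of the two outer parts of the cylinder with a thin neighborhood of the middle of $R$, and let $K\subset\bar U$ be as in Section 4. Keeping the straight ends fixed, we arrange that $K$ develops to a Legendrian curve in $\NN$.

Choose the function $r\le1$ in \eqref{frame} as follows. It equals $1$ near the endpoints. It decreases with slope at most $2/L$ along the straight ends, where $\kappa=0$. On the rest of $K$ it is a very small constant, adjusted so that $n=\int du/r$ is an integer. Then $h$ satisfies the hypotheses of Lemma \ref{shadow}, and $T_h$ lifts to an embedding of $[0,n]\times2\D$ in $\bar U$.

Remove from $U$ the preimage of the tube $T_h\psi([0,n]\times\D)$. This preimage is a ball containing $R$. Its boundary consists of the two end discs of $C$ and the triple cover of the side of the tube. Parametrize this triple cover so that it matches the first end disc. It then matches the second up to a deck transformation $z\mapsto\omega z$. By \eqref{psi}, the hole is $B(l_1,\dots,l_n;\omega)$, where $l_i=g_{j_i}$ for $i<n$ and $l_n\in\OO$.

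We have obtained an unbranched structure with holonomy $\rho$ on the complement of two such holes. Each hole is joined to $N_{m_0}$ by a copy of $I$.

\textit{Step 5. Filling the holes.} The two words are now fixed. Replace $N_{m_0}$ by a region $N_m$ that contains the two corresponding chains \eqref{chain}, separated by a level surface. This does not change $M$, the holonomy, or the holes.

The union of a hole, its copy of $I$, and its chain is a ball in $M$. We claim that this ball is fillable, by induction on $n$. For $n=1$ this is \eqref{last}. For $n>1$, consider the part made of the first block, $I$, $E_{j_1}\cup W_{j_1}$ and $V_1$. It is the union of $Z_{j_1}\cup W_{j_1}$ with the tunnel $g_{j_1}I$. Fill $Z_{j_1}\cup W_{j_1}$ by \eqref{step}. What remains consists of the other blocks, the tunnel, and the rest of the chain. This is the translate by $g_{j_1}$ of the ball belonging to $(l_2,\dots,l_n;\omega)$, so it is fillable by induction.

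Filling the two balls gives a structure $J_0$ on $M$ with holonomy $\rho$. This proves a).

\textit{Step 6. The values of $\mu$.} Let $M$ be a homology sphere. Then $\rho$ lifts to $\hat G$, since $H^2(M;\Z/2)=0$. The necessity of the congruence is \eqref{cong}.

The structure $J_0$ contains an untouched level surface of $S\times\R$. Cut along it and insert $S\times[0,j]$. This gives a structure on $M$ with holonomy $\rho$, whose developing section differs from that of $J_0$ by $j\,d(N)$. The inserted region contains at least $j-j_0$ disjoint copies of $W_*$, for a constant $j_0$. Replacing one copy by the other immersed ball of Lemma \ref{absorb} b) lowers the degree by 1. By Proposition \ref{deg} and Theorem \ref{prod} (iii), we obtain all the values
$$\mu(J_0)+j\,|d(N)|+i,\qquad 0\le i\le j-j_0 .$$
These include every sufficiently large element of $\mu(J_0)+\Z$, which proves b).
\end{proof}

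\section{Applications}

Let $\Sigma=\Sigma(a_1,\dots,a_n)$ be a Seifert fibered homology sphere, oriented as in \cite{khoi}, and put $a=a_1\cdots a_n$. For an irreducible representation $\rho$, let $p_i,q_i,r_i$ be the rotation numbers of the standard generators $x_i$ in the universal cover of ${\rm U}(2,1)$, as defined in \cite[Section 6]{khoi}. Theorem \ref{main} and the formula for $cs(\rho)$ in \cite[Theorem 6.1]{khoi} give the following.

\begin{corollary}
Suppose that $\rho:\fg(\Sigma)\to\PU$ has dense image. Then for every sufficiently large integer $m$ there is a spherical CR structure on $\Sigma$ with holonomy $\rho$ and
$$\mu=m-\frac a2\Big(\big(\textstyle\sum p_i\big)^2+\big(\sum q_i\big)^2+\big(\sum r_i\big)^2\Big).$$
\end{corollary}

Khoi lists five irreducible representations of $\fg(\Sigma(2,3,11))$ and leaves open whether they are holonomies. The first two have $cs(\rho)=13/66$.

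\begin{prop}\label{ex}
These two representations have dense image. Hence, for all large integers $m$, each is the holonomy of a spherical CR structure on $\Sigma(2,3,11)$ with $\mu=m-13/66$. Each is also the holonomy of a structure that induces the opposite orientation and has $\mu=m+13/66$.
\end{prop}
\begin{proof}
The image is generated by two matrices $A,B\in\SU$. The eigenvalues of $A$ are $1,-1,-1$, the trace of $B$ is $0$, and the eigenvalues of $AB$ are $\alpha^2,\alpha^3,\alpha^6$, where $\alpha=e^{\pm2\pi i/11}$.

Write $A=2P-1$, where $P$ is a self-adjoint projection of rank one, and put $z=\tr(AB)=2\tr(PB)$. Then
$$\tr(ABAB^{-1})=4\tr(PB)\tr(PB^{-1})-1=|z|^2-1 .$$
This trace is real, so $ABAB^{-1}$ has eigenvalues $1,\lambda,\lambda^{-1}$, where
$$\lambda+\lambda^{-1}=|z|^2-2=1+2\cos\tfrac{2\pi}{11}+2\cos\tfrac{6\pi}{11}+2\cos\tfrac{8\pi}{11}\approx1.09 .$$
Thus the eigenvalues are distinct and have modulus 1. The Galois automorphism $\alpha\mapsto\alpha^3$ takes $\lambda+\lambda^{-1}$ to approximately $3.23$, which exceeds 2. So $\lambda$ is not a root of unity, and the image is not discrete.

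Since the image is irreducible, it preserves no point of $\overline{H^2_\C}$, no geodesic, and no complex line. It preserves no totally real plane either, because then $AB$ would have a cube root of unity as an eigenvalue. A subgroup of $\PU$ with no fixed point in $\overline{H^2_\C}$ and no proper invariant totally geodesic subspace is discrete or dense \cite[Section 4]{cg}. So the image is dense.
\end{proof}

The proof shows that $G$ has a dense subgroup with two generators. Representations of free groups always lift to $\hat G$, so Theorem \ref{main} also gives structures on many manifolds that are not homology spheres.

\begin{corollary}
A closed oriented 3-manifold whose fundamental group maps onto a free group of rank two has a spherical CR structure inducing its orientation. In particular this holds for $M\#(\S^1\times\S^2)\#(\S^1\times\S^2)$, for every closed oriented $M$. It also holds for some finite cover of every closed hyperbolic 3-manifold.
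\end{corollary}

The last assertion uses Agol's theorem \cite{agol} that the fundamental group of a closed hyperbolic 3-manifold has a finite index subgroup mapping onto a nonabelian free group.

\begin{remark}
Some hypothesis on the image is needed in Theorem \ref{main}. For example, the trivial representation lifts to $\hat G$, but among closed manifolds it is a holonomy only on $\S^3$. Our argument does not cover discrete representations.

For a dense representation on a homology sphere, we do not know whether the set of values of $\mu$ is bounded below. By Step 6, every number in $-cs(\rho)+\Z$ would occur if Theorem \ref{prod} held with $d(N)=0$.
\end{remark}

\end{document}
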